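\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\aff}{\mathrm{aff}}
\newcommand*{\SL}{\mathrm{SL}}
\newcommand*{\GL}{\mathrm{GL}}
\newcommand*{\NP}{\mathsf{NP}}
\newcommand*{\PSPACE}{\mathsf{PSPACE}}
\newcommand*{\poly}{\mathsf{poly}}
\DeclareMathOperator{\grk}{grk}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\title[Exceptional primes and certificates]{Exceptional primes for sheaves on alcoves and certificates for Lusztig's character formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
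\subjclass[2020]{20G05, 20C08, 68Q15}

\begin{document}
\begin{abstract}
We prove that if Lusztig's character formula holds for $\SL_n$ in characteristic $p$, then the residue modulo $p$ of an explicit rational number is incompressible.
As a consequence, unless $\PSPACE$ collapses to the third level of the polynomial hierarchy, the formula admits no bound of the form $p > \exp(n^C)$.
More generally, it then has no polynomial-size certificates for a non-negligible proportion of primes.
\end{abstract}

\maketitle

\section{Introduction}
The algorithm of Braden and MacPherson~\cite{BM} attaches sheaves to a moment graph.
When the residue characteristic is $p>0$, it computes the stalks of parity sheaves~\cite{FW}.
On the moment graph of alcoves, these sheaves were studied by Lanini~\cite{La} and recently by Abe~\cite{Abe}, who constructed an action of Soergel bimodules on them.
A main reason for studying such sheaves is Lusztig's character formula~\cite{Lu}, and the main question is for which $p$ they behave as in characteristic zero.

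Lusztig's formula holds for large $p$~\cite{AJS}, and Fiebig used moment graphs to obtain an explicit but enormous bound~\cite{F1,F2}.
Williamson showed that a valid bound for $\SL_n$ is at least exponential in $n$~\cite{W}.
Baine and Tubbenhauer showed that, for fixed $p$, almost all Schubert varieties of large rank have $p$-torsion~\cite{BT}.
These results leave room for a bound such as $p>\exp(n^C)$, or for a manageable criterion which recognizes most of the good primes.
In this paper we show that either one would have a drastic consequence in complexity theory.

We say that a prime $p$ is \emph{exceptional for $n$} if the $p$-canonical basis of the Hecke algebra of $S_n$ differs from the Kazhdan-Lusztig basis.
For $p>n$, this can be read from the Braden-MacPherson sheaves on the alcoves around the origin (Proposition~\ref{prop:alcoves}).
If $p\ge 2n$ is exceptional for $n$, then Lusztig's formula fails for $\SL_n$ in characteristic $p$; see \cite{So} and \cite[Section~7]{W}.

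Our first theorem produces exceptional primes from arbitrary computations in bounded space.
Let $1\le \ell\le s$.
A \emph{description of size $(\ell,s)$} is a sequence of at most $s$ Boolean functions of variables $i_0,\ldots,i_{s-1}$ with the following properties.
Each term is a variable, the negation of an earlier term, the conjunction of two earlier terms, or the result of applying a quantifier $\forall i_j$ to an earlier term.
The last term $f$ depends only on $i_0,\ldots,i_{\ell-1}$.
We regard $f$ as a function of $i=\sum_{j<\ell}i_j2^j$, and say that the sequence describes the integer
\[
B=\sum_{0\le i<2^\ell}f(i)2^i.
\]
Thus $B$ can have exponentially many digits.
By~\cite{SM}, any integer whose digits can be computed in small space has a small description.
Put
\[
\gamma(t)=\prod_{k=1}^4\left(\frac{k^2t^2}{256-k^2t^2}\right)^{5-k},\qquad
\delta_0=\frac15,\qquad \delta_{j+1}=\gamma(\delta_j),
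\]
and
\[
\xi_{\ell,s}=\left(\frac{44}{3}\right)^{\ell}6^{2^\ell-1}\,\frac{2+\delta_{6s}}{\delta_{6s}^2}.
\]
The precise formula is not important.
What matters is that $\xi_{\ell,s}$ is obtained by $O(s)$ arithmetic operations and depends on nothing but $\ell$ and $s$.

\begin{thm}\label{thm:incompressible}
There is a constant $K$ with the following property.
Let $1\le\ell\le s$ and $n\ge Ks^2$, and let $p\ge 13$ be a prime which is not exceptional for $n$.
Then all the divisions in the definition of $\xi_{\ell,s}$ are by units of $\Z_{(p)}$, and
\[
B\not\equiv\xi_{\ell,s}\pmod p
\]
for every integer $B$ which has a description of size $(\ell,s)$.
\end{thm}

So the validity of Lusztig's formula in one characteristic certifies that a whole residue class consists of incompressible integers.
Our second theorem exploits this.
For the complexity classes we refer to~\cite{AB}.
In an input $(n,p)$, the integer $n$ is written in unary and $p$ in binary.

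\begin{thm}\label{thm:certificates}
Let $\mathcal{C}$ be a set of pairs $(n,p)$ such that $p$ is a prime which is not exceptional for $n$.
Assume the following.
\begin{enumerate}
\item $\mathcal{C}$ belongs to $\NP/\poly$.
\item There is $C\ge1$ such that, for each sufficiently large $n$, there is $m$ with $n\le m\le n^C$ for which at least $2^m/m^C$ primes $p$ with $m$ binary digits satisfy $(n,p)\in\mathcal{C}$.
\end{enumerate}
Then $\PSPACE=\Sigma_3^{\mathrm{P}}$.
\end{thm}

\begin{cor}\label{cor:main}
Assume that $\PSPACE\ne\Sigma_3^{\mathrm{P}}$, and let $C\ge 1$.
\begin{enumerate}
\item For infinitely many $n$, Lusztig's formula fails for $\SL_n$ in some characteristic $p>\exp(n^C)$.
\item Fix a sound proof system whose proofs can be checked in polynomial time.
Then infinitely many $n$ have the following property.
For every $m$ with $n\le m\le n^C$, there are fewer than $2^m/m^C$ primes $p$ with $m$ binary digits for which Lusztig's formula for $\SL_n$ in characteristic $p$ has a proof of length at most $n^C$.
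\end{enumerate}
\end{cor}

Theorems~\ref{thm:incompressible} and~\ref{thm:certificates} are unconditional.
The corollary is not, and we do not prove an unconditional lower bound of this size.
Its hypothesis holds, for example, if the polynomial hierarchy does not collapse.
No conjecture on the distribution of primes is used.

We outline the proof.
In Section~\ref{sec:networks} we show that five small expressions in symmetric groups can be connected along an arbitrary graph, and we compute the resulting intersection form exactly.
The idea of embedding a calculation into an intersection form by adding strands is due to Williamson~\cite{W}, and our tool is the formula of He and Williamson~\cite{HW}.
Williamson's forms have size $1\times1$, while ours have exponential size.
In Section~\ref{sec:programs} we prove that these forms compute sums and parallel sums, in the sense of Anderson and Duffin~\cite{AD}, of non-commuting positive operators.
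In Section~\ref{sec:proofs} we use this to evaluate quantifiers.
The step from Theorem~\ref{thm:incompressible} to Theorem~\ref{thm:certificates} follows the pattern of natural proofs~\cite{RR}, in the form given in~\cite{ABKMR}.
For a related link between large prime factors and lower bounds in complexity theory, see Korten~\cite{Ko}.

\section{Exceptional primes}
\subsection{Notation}
We regard $u\in S_n$ as the arrangement $u(1)\,u(2)\cdots u(n)$ of \emph{strands} $1,\ldots,n$.
Right multiplication by $s_i=(i,i+1)$ exchanges the strands in positions $i$ and $i+1$.
Let $R=\Z[t_1,\ldots,t_n]$ with $u(t_i)=t_{u(i)}$, and put $\alpha_i=t_i-t_{i+1}$ and $\partial_i=(1-s_i)/\alpha_i$.
We give each $t_i$ degree one.
The nil Hecke ring is a free left $R$-module with basis $\{D_u\}_{u\in S_n}$.
With $D_i=D_{s_i}$, we have
\begin{equation}\label{eq:nilHecke}
D_ig=s_i(g)D_i+\partial_i(g),\qquad D_igD_i=\partial_i(g)D_i\qquad(g\in R).
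\end{equation}
Moreover $D_uD_{u'}$ is $D_{uu'}$ if the lengths add, and zero otherwise.

Let ${}^ph_{y,w}$ and $h_{y,w}$ be the $p$-Kazhdan-Lusztig and Kazhdan-Lusztig polynomials.
They do not change when we pass to a standard parabolic subgroup.
Hence a prime which is exceptional for $n$ is exceptional for every larger integer.

\subsection{Alcoves}
In this subsection we use the notation of~\cite{Abe} for the adjoint root datum of type $A_{n-1}$, with coefficients in $\Z_p$ and $p>n$.
We identify $W_{\aff,0}$ with $S_n$.

\begin{prop}\label{prop:alcoves}
For $y,w\in W_{\aff,0}$ we have $\grk\mathcal{B}^{\mathcal{A}}(A_0^-w)^{A_0^-y}=v^{\ell(y)-\ell(w)}\,{}^ph_{y,w}$.
In particular, $p$ is exceptional for $n$ if and only if one of these graded ranks differs from $v^{\ell(y)-\ell(w)}h_{y,w}$.
\end{prop}
\begin{proof}
If $A\le xA$ with $x\in W'_{\aff}$, then $x(a)-a$ is a non-negative combination of positive coroots for every $a\in\overline{A}$.
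This is clear for a generating relation $A<\alpha\uparrow A$, and so holds in general.
Applying it to $A_0^-\le xA_0^-\le A_0^+$, we get $x(0)=0$.
Hence the interval $[A_0^-,A_0^+]$ consists of the alcoves whose closure contains $0$.
The generating relations in it are $A<s_\alpha A$, where $\alpha$ is a positive root which is negative on $A$.
Therefore $w\mapsto A_0^-w$ identifies the moment graph of $W_{\aff,0}$, with its order and labels, with this interval.
The stalk of $\mathcal{B}^{\mathcal{A}}(A)$ at $A'$ is computed inside $[A',A]$.
So the left hand side is $\grk\mathcal{B}^{W_{\aff}}(w)^y$, which equals the right hand side by~\cite[4.1]{Abe}.
\end{proof}

\subsection{Intersection forms}
Let $\underline{w}=(s_{i_1},\ldots,s_{i_N})$ be an expression, not necessarily reduced.
A subexpression is a sequence $e\in\{0,1\}^N$, and its product is $s_{i_1}^{e_1}\cdots s_{i_N}^{e_N}$.
The $j$-th letter acts on two adjacent strands of the arrangement given by the first $j-1$ letters.
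We decorate it by $U$ if these strands are in increasing order, and by $D$ otherwise.
So each letter has a type $U0$, $U1$, $D0$ or $D1$.
The \emph{defect} of $e$ is $\#U0-\#D0$.
If $e$ and $e'$ have no $D1$, put $f(e,e')=f_1\cdots f_N$, where
\[
f_j=\begin{cases}
\alpha_{i_j}&\text{if the $j$-th letter is $U0$ in both $e$ and $e'$},\\
1&\text{if it is $U0$ in exactly one of them},\\
D_{i_j}&\text{otherwise}.
\end{cases}
\]

\begin{thm}[{\cite[Theorem~5.1]{HW}, \cite[Section~4]{W}}]\label{thm:HW}
Let $x\in S_n$.
Assume that all subexpressions of $\underline{w}$ with product $x$ have non-negative defect, and that those of defect zero have no $D1$.
Let $M$ be the integer matrix indexed by the latter, whose $(e,e')$-entry is the coefficient of $D_x$ in $f(e,e')$.
Then, over a field of characteristic different from $2$, the multiplicity of $B_x$ in the Bott-Samelson bimodule of $\underline{w}$ is the rank of $M$ over that field.
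In particular, if $p$ is odd and the rank of $M$ over $\F_p$ is smaller than its rank over $\Q$, then $p$ is exceptional for $n$.
\end{thm}

We identify symmetric matrices with quadratic forms.

\section{Networks}\label{sec:networks}
\subsection{Gadgets}
Fix some disjoint pairs $\{i,i+1\}\subset\{1,\ldots,k\}$, called \emph{ports}.
The other strands are called \emph{single}.
Let $W_P\subset S_k$ be generated by the transpositions of the ports.

\begin{defn}\label{defn:gadget}
A \emph{gadget} of degree $d$ consists of such a set of ports, an expression $\underline{u}$ in $S_k$, and an element $x\in S_k$ in which the two strands of each port are adjacent and in increasing order.
We require the following.
\begin{enumerate}
\item[(G1)] A subexpression with product in $W_Px$ has product $x$, and none of its letters acts on the two strands of one port.
\item[(G2)] The minimal defect of these subexpressions is $d$. Those of defect $d$ have no $D1$. We denote the set of them by $E$.
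\item[(G3)] For $e,e'\in E$ we have $f(e,e')\in m(e,e')D_x+\sum_{\ell(u)<\ell(x)}RD_u$, where $m(e,e')$ is homogeneous of degree $d$.
\end{enumerate}
\end{defn}

To each port $a=\{i,i+1\}$ we attach a variable $z_a$ with $z_a^2=0$.
Consider the specialization
\begin{equation}\label{eq:specialization}
t_i\mapsto -z_a,\quad t_{i+1}\mapsto z_a\quad(a=\{i,i+1\}\text{ a port}),\qquad t_j\mapsto0\quad(j\text{ single}).
\end{equation}
The \emph{form} of the gadget is the image of $(m(e,e'))$.
It is a quadratic form on $\Z^E$ with coefficients in $\Z[z_a]/(z_a^2)$, and we consider it up to an overall sign.

A single strand $i$ is called a \emph{source} if all smaller strands lie to its right in $x$.
It is called a \emph{sink} if all larger strands lie to its left in $x$.

\begin{lem}\label{lem:partner}
Let $i$ be a source (resp.\ sink) of a gadget.
Insert a new strand immediately to its left (resp.\ right), both in the initial arrangement and in $x$, and declare these two strands a port.
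Then there is a gadget with these data which has the same degree and, after relabeling the variables with their strands, the same matrix $(m(e,e'))$.
\end{lem}
\begin{proof}
The two cases are mirror images, so we treat a source.
Put $j=x^{-1}(i)$.
The new strand gets the label $i$, and the old labels $\ge i$ increase by one.
In the new element $x'$, the new port occupies the positions $j$ and $j+1$.
Let $\underline{u}^+$ be $\underline{u}$ with all indices increased by one, and consider
\[
(s_{i-1},\ldots,s_1)\;\underline{u}^+\;(s_1,\ldots,s_{j-1}).
\]
Take a subexpression whose product is $x'$ up to exchanges inside ports.
Let $a$ be the strand in position $1$ after the first part.
Then $a\le i$, and $a$ ends in a position at most $j$.
The strands smaller than $i$ end to the right of the new port, so $a=i$.
This strand ends in position $j$ or $j+1$, hence in position $j$.
Therefore all letters of the first and third parts are used.
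They exchange $i$ with smaller strands in the first part, and with strands larger than $i+1$ in the third part.
So they have type $U1$ and do not act on a port.
The middle part is a subexpression of $\underline{u}$ with product in $W_Px$, with its original decorations.
This gives (G1) and (G2).
Finally, $\ell(x')=\ell(x)+(i-1)+(j-1)$, so (G3) follows from~\eqref{eq:nilHecke}.
\end{proof}

The other sources and sinks remain sources and sinks, so the lemma can be iterated.

\subsection{Five gadgets}
Let $a_1,a_2$ be the coordinates on $\Z^2$ and put $a_0=a_1+a_2$.

\begin{prop}\label{prop:gadgets}
There are gadgets with at most eight strands and the following forms.
\[
\begin{array}{lll}
\text{terminals:}&1\text{ and }z_0&\text{(one port each)},\\
\text{series:}&z_1z_2+z_0z_2+z_0z_1&\text{(three ports)},\\
\text{fan:}&z_0+z_1+z_2&\text{(three ports)},\\
\text{parallel:}&z_1z_2a_0^2+z_0z_2a_1^2+z_0z_1a_2^2&\text{(three ports)}.
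\end{array}
\]
The last one is a form on $\Z^2$, and the others are forms on $\Z$.
\end{prop}
\begin{proof}
For the terminals, take $x=1$ and the port $\{1,2\}$, with the empty expression in $S_2$ or the expression $(s_2)$ in $S_3$.
For the series gadget, take $x=1$, the ports $\{1,2\},\{3,4\},\{5,6\}$ and the expression $(s_2,s_4)$.
Its form is the image of $\alpha_2\alpha_4$, namely $(z_0+z_1)(z_1+z_2)$.
Since $z_1^2=0$, this is as stated.

For the fan, we start with no ports, the expression $(s_1,s_2,s_3,s_2,s_1)$ and $x=2143$.
The subexpressions with product $x$ are $10100$, of type $(U1,U0,U1,U0,D0)$ and defect $1$, and $00101$, of defect $3$.
For the first one, $f=D_1\alpha_2D_3\alpha_2D_1$.
By~\eqref{eq:nilHecke},
\[
m=\partial_1\bigl((t_2-t_3)(t_2-t_4)\bigr)=-(t_1+t_2-t_3-t_4).
\]
We apply Lemma~\ref{lem:partner} to the sources $1,2$ and the sink $3$.
Then $t_1,t_2,-t_3$ specialize to the three port variables and $t_4$ to zero.

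For the parallel gadget, we start with no ports, the expression
\[
(s_2,s_1,s_3,s_2,s_4,s_3,s_2,s_1)
\]
and $x=31524$.
The strand $5$ must end in position $3$, so the fifth, sixth and seventh letters are $1,1,0$.
The first four letters must then give $3124$ or $1324$.
Hence there are exactly three subexpressions with product $x$:
\begin{align*}
e_1&=(U1,U1,U0,U0,U1,U1,U0,D0),\\
e_2&=(U1,U0,U0,D0,U1,U1,U0,U1),\\
e_3&=(U0,U0,U0,U1,U1,U1,U0,U1).
\end{align*}
Their defects are $2,2,4$.
We have
\begin{align*}
f(e_1,e_1)&=D_2D_1\alpha_3\alpha_2D_4D_3\alpha_2D_1,\\
f(e_1,e_2)&=D_2\alpha_3D_4D_3\alpha_2D_1,\\
f(e_2,e_2)&=D_2\alpha_1\alpha_3D_2D_4D_3\alpha_2D_1.
\end{align*}
Put $y_1=t_1-t_2$, $y_2=t_2-t_4$ and $y_0=t_3-t_5$.
Since $D_x=D_2D_4D_3D_1$, the relations~\eqref{eq:nilHecke} give (G3) with
\begin{align*}
m(e_1,e_1)&=s_2\partial_1\bigl(\alpha_3\alpha_2(t_2-t_5)\bigr)=-y_2(y_1+y_0),\\
m(e_1,e_2)&=s_2(\alpha_3)\,y_0=y_2y_0,\\
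m(e_2,e_2)&=\partial_2(\alpha_1\alpha_3)\,y_0=-(y_1+y_2)y_0.
\end{align*}
In the coordinates $c_1,c_2$ dual to $e_1,e_2$, this quadratic form is
\[
-\bigl(y_1y_2c_1^2+y_0y_2(c_1-c_2)^2+y_0y_1c_2^2\bigr).
\]
Put $a_1=c_1-c_2$ and $a_2=c_2$, and apply Lemma~\ref{lem:partner} to the sources $1,3$ and the sink $4$.
Then $t_2$ and $t_5$ specialize to zero, and $y_0,y_1,y_2$ to the three port variables.
\end{proof}

The group $\GL_2(\Z)$ induces all permutations of $a_0^2,a_1^2,a_2^2$.
Hence each of these five forms is symmetric in its ports, up to an automorphism of its lattice.

\subsection{The intersection form of a network}
A \emph{network} is a finite collection of the gadgets in Proposition~\ref{prop:gadgets}, together with a set of disjoint pairs of ports, called \emph{edges}.
The two ports of an edge must belong to different gadgets.
A port which lies in no edge is called \emph{free}, and a network without free ports is called \emph{closed}.

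The \emph{form} of a network is defined as follows.
Take the tensor product of the forms of the gadgets.
Keep those monomials which contain exactly one of $z_a,z_b$ for each edge $\{a,b\}$.
Then replace the variables of the non-free ports by $1$.
The result is homogeneous in the variables of the free ports.
Its degree is the sum of the degrees of the gadgets minus the number of edges, and we call it the degree of the network.

\begin{thm}\label{thm:network}
Let $M$ be the form of a closed network of degree zero with $r$ gadgets.
If $p$ is odd and the rank of $M$ over $\F_p$ is smaller than its rank over $\Q$, then $p$ is exceptional for $8r$.
\end{thm}
\begin{proof}
We realize $M$, up to sign and isomorphism, as the matrix in Theorem~\ref{thm:HW}.

\emph{The expression.}
Place the gadgets $(\underline{u}_g,x_g)$ side by side in $S_n$, where $n\le 8r$.
Let $W_J$ be the product of their symmetric groups, and put $x_G=\prod_gx_g$.
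Choose a total order on the edges.
By the symmetry of the five forms, we may assume that the ports of each gadget, read from left to right in $x_g$, belong to an increasing sequence of edges.
By a \emph{group} we mean either the four strands of an edge or one single strand.
We extend the order of the edges to an order of the groups which is increasing along each $x_g$.
This is possible because each single strand belongs to only one gadget.

Let $v$ be the arrangement which lists the groups in this order, with the strands of each group increasing.
Let $W_{J'}$ be the parabolic subgroup which permutes the positions of each group, and put $W_{P'}=v^{-1}W_Pv\subset W_{J'}$ and $y=x_G^{-1}v$.
By construction, $y$ preserves the relative order inside each gadget and inside each group.
Hence it is the minimal element of $W_JyW_{J'}$.
A gadget meets a group in at most one port or one single strand.
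Therefore
\begin{equation}\label{eq:intersection}
W_J\cap yW_{J'}y^{-1}=yW_{P'}y^{-1}=x_G^{-1}W_Px_G.
\end{equation}
Let $w_P$ and $w_{P'}$ be the longest elements of $W_P$ and $W_{P'}$.
We put $x=w_Pv=vw_{P'}$ and
\[
\underline{w}=\underline{w}_P\;\underline{u}_1\cdots\underline{u}_r\;\underline{y}\;\underline{b}\;\underline{w}_{P'}.
\]
Here $\underline{w}_P,\underline{y},\underline{w}_{P'}$ are reduced expressions.
The expression $\underline{b}$ has one letter for each edge, namely the simple reflection between the positions of its two ports in $v$.

\emph{The subexpressions.}
Take a subexpression with product $x$, and let $\sigma,u,y',b,\sigma'$ be the products of its five parts.
Then $y'\le y$ and $y'\in W_JyW_{J'}$.
Hence $y'=y$, and all letters of $\underline{y}$ are used.
By~\eqref{eq:intersection}, we have $b\in W_{P'}$ and $u\in W_Px_G$.
So no letter of $\underline{b}$ is used, and $u=x_G$ by (G1).
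Finally, for each port, exactly one of its two letters in $\underline{w}_P$ and $\underline{w}_{P'}$ is used.
Conversely, all such choices give $x$.

By (G1), the decorations inside a gadget do not depend on $\sigma$.
The letters of $\underline{y}$ have type $U1$, and those of $\underline{b}$ have type $U0$.
The two letters of a port have types $(U1,D0)$ or $(U0,U1)$.
Let $N$ be the number of edges.
There are $2N$ ports, and the degrees of the gadgets add up to $N$.
Hence the defect is at least $N+N-2N=0$.
It is zero exactly when every port has type $(U1,D0)$ and every gadget carries an element of its set $E_g$.
So the subexpressions of defect zero are indexed by $\prod_gE_g$, and they have no $D1$.

\emph{The matrix.}
For two such subexpressions $e=(e_g)$ and $e'=(e'_g)$, we have
\[
f(e,e')=D_{w_P}\Bigl(\prod_gf(e_g,e'_g)\Bigr)D_y\Bigl(\prod_{s_i\in\underline{b}}\alpha_i\Bigr)D_{w_{P'}}.
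\]
By (G3), the product of the three middle factors is $hD_v$ plus terms in $RD_{u'}$ with $\ell(u')<\ell(v)$, where
\[
h=\prod_gm_g(e_g,e'_g)\prod_{s_i\in\underline{b}}v(\alpha_i).
\]
A term in $RD_{u'}$ contributes only to basis elements indexed by $W_Pu'W_{P'}$.
Since $v$ is minimal in $W_PvW_{P'}=W_Pv$, the lower terms do not contribute to $D_x$.
The remaining term is
\[
D_{w_P}hD_vD_{w_{P'}}=D_{w_P}hD_{w_P}D_v=\partial_{w_P}(h)D_x,
\]
where $\partial_{w_P}$ is the product of the operators $\partial_i$ for the ports.
The polynomial $h$ has degree $2N$.
The kernel of~\eqref{eq:specialization} is generated by $W_P$-invariants of positive degree.
Hence the integer $\partial_{w_P}(h)$ is the coefficient of $\prod_az_a$ in the specialization of $h$.
The root $v(\alpha_i)$ belonging to an edge $\{a,b\}$ specializes to $z_a+z_b$.
This coefficient is therefore the $(e,e')$-entry of $M$, up to a sign independent of $e$ and $e'$.
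\end{proof}

\section{Programs}\label{sec:programs}
\subsection{Linear networks}
A network of degree one is called \emph{linear}.
Its form is $\sum_az_aM_a$, where $a$ runs through the free ports.
We call the integral quadratic forms $M_a$ its \emph{registers}.

A \emph{gate} is a network whose free ports are divided into inputs, with variables $y_i$, and outputs, with variables $z_o$, and whose form is
\[
A\prod_iy_i+\sum_{i,o}A_{io}\,z_o\prod_{i'\ne i}y_{i'}.
\]
Join each input $i$ of a gate to a free port of a linear network, and let $M_i$ be the register of this port.
The following is immediate from the definition of the form of a network.
\begin{equation}\label{eq:gate}
\begin{minipage}{0.85\textwidth}
The resulting network is linear.
An output $o$ has the register $\sum_iA_{io}\otimes M_i$.
Each old port $a$ which is still free has the register $A\otimes M_a$.
\end{minipage}
\end{equation}
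Thus the terminal $z_0$ deletes a register, the fan duplicates one, and the series gadget replaces two registers by their sum.
The parallel gadget replaces $M_1,M_2$ by $a_1^2\otimes M_1+a_2^2\otimes M_2$, and each other register $M_a$ by $a_0^2\otimes M_a$.
If only one register $M$ is left, then joining the terminal $1$ gives a closed network of degree zero with form $M$.

The next gate is the source of non-commuting operators.
Put
\[
T_k=\sum_{i\ne k}a_i^2\quad(k=0,1,2),\qquad T=T_0+T_1+T_2=2(a_0^2+a_1^2+a_2^2).
\]

\begin{lem}\label{lem:qubit}
There is a gate with one input and three outputs whose form is $yT+z_0T_0+z_1T_1+z_2T_2$.
\end{lem}
\begin{proof}
Take a parallel gadget, a series gadget and three fans.
For $k=0,1,2$, join the $k$-th fan to the $k$-th port of the parallel gadget and to the $k$-th port of the series gadget.
A monomial of the parallel gadget omits one port $i$ and has the coefficient $a_i^2$.
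A monomial of the series gadget omits one port $j$.
The fans $i$ and $j$ have to supply the variables on these two edges.
Each fan supplies one variable, so $i\ne j$, and the third fan supplies its free variable.
Hence we get a linear network with the registers $T_0,T_1,T_2$.
By duplicating and adding, we obtain a fourth register $T$.
We use its port as the input.
\end{proof}

We equip $\Q^2$ with the scalar product $T$, whose matrix is $2\bigl(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\bigr)$, and identify quadratic forms with self-adjoint operators.
Then $a_k^2$ corresponds to $\Pi_k/3$, where $\Pi_k$ is an orthogonal projector of rank one, and
\begin{equation}\label{eq:projectors}
\Pi_0+\Pi_1+\Pi_2=\tfrac32,\qquad \tr(\Pi_0\Pi_1)=\tfrac14.
\end{equation}
The form $T_k$ corresponds to $\tau_k=\frac12-\frac13\Pi_k$.

\subsection{Sums and parallel sums}
Let $V=(\Q^2)^{\otimes s}$ with the product scalar product, and let $V_p=(\Z_{(p)}^2)^{\otimes s}$.
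For $p\ge5$ the scalar product is unimodular on $V_p$.
For positive definite operators $\theta,\theta'$ on $V$, the \emph{parallel sum} is
\[
\theta\parallel\theta'=(\theta^{-1}+\theta'^{-1})^{-1}=\theta(\theta+\theta')^{-1}\theta'=\theta'(\theta+\theta')^{-1}\theta.
\]

\begin{defn}
A \emph{program of length $t$} is a list of operators on $V$ obtained as follows.
We start with the identity and the $3s$ operators given by some $\tau_k$ acting on one tensor factor.
Then we append $t$ operators, each of which is the sum or the parallel sum of two earlier ones.
\end{defn}

All operators in a program are self-adjoint and positive definite.

\begin{prop}\label{prop:program}
There is a constant $K_0$ with the following property.
If $p\ge5$ is not exceptional for $K_0(s+t)$, then every operator in a program of length $t$ belongs to $\GL(V_p)$.
\end{prop}
\begin{proof}
We say that a linear network \emph{represents} operators $(\theta_a)$ if its lattice over $\Z_{(p)}$ has a decomposition $V_p\oplus V'$ which is orthogonal for every register, and $M_a$ restricts to the form $\langle v,\theta_av\rangle$ on $V_p$.

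We start with the terminal $z_0$, which is a linear network with the register $1$.
Then, $s$ times, we duplicate the register corresponding to the identity and feed one copy into the gate of Lemma~\ref{lem:qubit}.
By~\eqref{eq:gate}, the result represents the initial operators.
They belong to $\GL(V_p)$.

Suppose that a network represents an initial part of the program, all of whose operators are in $\GL(V_p)$.
Let the next operator be formed from $\theta_1$ and $\theta_2$.
We duplicate these two registers.
Assume first that $\theta_1+\theta_2\in\GL(V_p)$.
Then $\theta_1\parallel\theta_2\in\GL(V_p)$ as well.
For a sum, we use a series gadget.
For a parallel sum, we use a parallel gadget.
In the new lattice, $\Z^2\otimes V'$ is orthogonal to $\Z^2\otimes V_p$ for all registers.
We write an element of $\Z^2\otimes V_p$ as $(v_1,v_2)$ and make the invertible substitution
\[
v_1=(\theta_1+\theta_2)^{-1}\theta_2v+h,\qquad v_2=(\theta_1+\theta_2)^{-1}\theta_1v-h.
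\]
The new register is
\[
\langle v_1,\theta_1v_1\rangle+\langle v_2,\theta_2v_2\rangle
=\langle v,(\theta_1\parallel\theta_2)v\rangle+\langle h,(\theta_1+\theta_2)h\rangle.
\]
Each other register is $\langle v_1+v_2,\theta_a(v_1+v_2)\rangle=\langle v,\theta_av\rangle$.
Hence the new network represents one more step of the program.

Now assume that $\theta_1+\theta_2\notin\GL(V_p)$.
We add the two registers, delete all others and close the network.
Its form over $\Z_{(p)}$ has $\langle v,(\theta_1+\theta_2)v\rangle$ as an orthogonal summand.
This summand is non-degenerate over $\Q$ and degenerate over $\F_p$.
So the rank of the whole form drops modulo $p$.
We have used $O(s+t)$ gadgets, and this contradicts Theorem~\ref{thm:network} if $K_0$ is large enough.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
\subsection{Stored operators}
While constructing a program, we say that $\theta$ is \emph{available} if both $\theta$ and $\theta^{-1}$ occur in it.
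If $\theta$ and $\theta'$ are available, then $\theta+\theta'$ becomes available in two steps, because $(\theta+\theta')^{-1}=\theta^{-1}\parallel\theta'^{-1}$.
Hence sums, inverses and multiples by a fixed positive rational number cost $O(1)$ steps.

For a self-adjoint operator $Z$ with spectrum in $(-1,1)$, put
\[
X(Z)=(1+Z)(1-Z)^{-1},\qquad \mu(Z)=Z(2+Z)^{-1}.
\]
We say that $Z$ is \emph{stored} if $X(Z)$ is available.

\begin{lem}\label{lem:stored}
Let $Z,Z',Z_1,\ldots,Z_4$ be stored.
Each of the following can be achieved in $O(1)$ steps.
\begin{enumerate}
\item A fixed rational scalar in $(-1,1)$ is stored, and $-Z$ is stored.
\item $(Z+c)/(1+c)$ is stored, for a fixed rational number $c>0$.
\item $ZZ'$ is stored, provided that $Z$ and $Z'$ commute.
\item $1+Z$ and $1-Z$ are available.
\item $\mu\bigl((Z_1+\cdots+Z_4)/4\bigr)$ is stored.
\item $\Pi_k/5$, acting on a given tensor factor, is stored.
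\end{enumerate}
\end{lem}
\begin{proof}
Put $X=X(Z)$ and $X'=X(Z')$.
The first four statements follow from
\begin{gather*}
X(-Z)=X^{-1},\qquad X\Bigl(\frac{Z+c}{1+c}\Bigr)=(1+c)X+c,\\
X(ZZ')=(X+X')^{-1}+(X^{-1}+X'^{-1})^{-1},\qquad 1\pm Z=2(1+X^{\mp1})^{-1}.
\end{gather*}
Since $X(\mu(Y))=1+Y$, (5) follows from (4) by averaging the operators $1+Z_i$.
For (6), let $\{i,j,k\}=\{0,1,2\}$.
By~\eqref{eq:projectors},
\[
X(\Pi_k/5)=1+\tfrac12\Pi_k=\tfrac32(\tau_i+\tau_j)+\tfrac14,\qquad X(\Pi_k/5)^{-1}=1-\tfrac13\Pi_k=\tau_k+\tfrac12.
\]
Both are obtained by sums and by halving, which is the operation $\theta\parallel\theta$.
\end{proof}

\subsection{Projectors}
Let $\delta\in(0,1)$ be a stored rational scalar.
We say that an orthogonal projector $F$ is \emph{stored at scale $\delta$} if $\delta F$ is stored.
Put $\Sigma=\{0,\frac12,1,\frac32,2\}$.
We write $E_r(S)$ for the projector onto the $r$-eigenspace of a self-adjoint operator $S$.

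\begin{lem}\label{lem:round}
Let $F$ and $F'$ be stored at scale $\delta$, and assume that the spectrum of $F+F'$ is contained in $\Sigma$.
Then, after $O(1)$ steps, $\gamma(\delta)$ is stored and $E_r(F+F')$ is stored at scale $\gamma(\delta)$ for each $r\in\Sigma$.
\end{lem}
\begin{proof}
Put $S=F+F'$.
For $r'\in\Sigma$, the operator $\delta(S-r')/4$ is the average of $\delta F$, $\delta F'$ and two copies of $-\delta r'/2$.
So we can store $\mu(\delta(S-r')/4)$.
In the same way we can store the scalars $\mu(\delta(r-r')/4)$.
All these operators commute, so we can store
\[
\prod_{r'\ne r}\mu\bigl(\delta(S-r')/4\bigr)=\gamma_rE_r(S),\qquad\text{where }\gamma_r=\prod_{r'\ne r}\mu\bigl(\delta(r-r')/4\bigr).
\]
Now multiply by the scalars $\gamma_{r'}$ with $r'\ne r$.
There are $5-k$ unordered pairs in $\Sigma$ at distance $k/2$, and
\[
\mu(k\delta/8)\,\mu(-k\delta/8)=-\frac{k^2\delta^2}{256-k^2\delta^2}.
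\]
Hence $\prod_{r\in\Sigma}\gamma_r=\gamma(\delta)$.
\end{proof}

By a \emph{round} we mean an application of this lemma to several pairs at the same scale.
Since $F=E_1(F+0)$, we can carry any projector to the next scale.
In one round we also obtain
\begin{itemize}
\item the complement $1-F=E_0(F+0)$;
\item the product $FF'=E_2(F+F')$, if $F$ and $F'$ commute;
\item the sum $F+F'=E_1(F+F')$, if $FF'=0$.
\end{itemize}

Number the tensor factors of $V$ by $0,\ldots,s-1$.
Let $I_j$ and $Q_j$ be the operators $\Pi_0$ and $\Pi_1$ acting on the $j$-th factor.
The projectors $I_j$ commute.
We identify a Boolean function of $i_0,\ldots,i_{s-1}$ with the projector obtained by substituting $I_j$ for $i_j$.

\begin{lem}\label{lem:quantifier}
Assume that a Boolean function $F$ and the projectors $I_j$, $1-I_j$, $Q_j$, $1-Q_j$ are stored at the same scale.
Then $\forall i_j\,F$ can be stored in four rounds.
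\end{lem}
\begin{proof}
Write $F=F_1I_j+F_0(1-I_j)$, where $F_0$ and $F_1$ act only on the other tensor factors.
In the first round we store $F_1I_j$ and $F_0(1-I_j)$.
Put
\[
S_1=F_1I_j+Q_j,\qquad S_0=F_0(1-I_j)+(1-Q_j).
\]
By~\eqref{eq:projectors}, the eigenvalues of $\Pi_0+\Pi_1$ are $1/2$ and $3/2$, and so are those of $2-\Pi_0-\Pi_1$.
Hence $S_b$ has the eigenvalues $1/2$ and $3/2$ on the image of $F_b$, and the eigenvalues $0$ and $1$ on its kernel.
Therefore $F_b=E_{1/2}(S_b)+E_{3/2}(S_b)$ for $b=0,1$.
This takes two more rounds.
In the fourth round we store $F_0F_1=\forall i_j\,F$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:incompressible}}
Let $B=\sum_if(i)2^i$ have a description of size $(\ell,s)$.
We construct a program of length $O(s^2)$.

By Lemma~\ref{lem:stored}, we store all $I_j$ and $Q_j$ at scale $\delta_0=1/5$.
In one round we store their complements.
By Lemma~\ref{lem:quantifier}, each term of the description takes at most four rounds.
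In at most $s$ further rounds we store the projector $Q=Q_0\cdots Q_{\ell-1}$.
We add idle rounds so that the total is exactly $6s$.
In each round we carry $O(s)$ projectors.
So, after $O(s^2)$ steps, $f$ and $Q$ are stored at scale $\delta=\delta_{6s}$.

Applying Lemma~\ref{lem:stored}~(2) to $I_j/5$ with $c=1/5$ and $c=1/10$, we store $(1+I_j)/6$ and $(1+2I_j)/11$.
By repeated squaring, in $O(\ell^2)$ steps we store
\[
Z=\delta f\prod_{j<\ell}\Bigl(\frac{1+I_j}{6}\Bigr)^{2^j}\frac{1+2I_j}{11}.
\]
For $0\le i<2^\ell$, let $F_{(i)}$ be the projector onto the subspace on which $I_0,\ldots,I_{\ell-1}$ act by the binary digits of $i$.
Let $|i|$ be the sum of these digits.
On this subspace, $Z$ acts by the scalar $\delta f(i)\,2^i3^{|i|}6^{1-2^\ell}11^{-\ell}$.
By~\eqref{eq:projectors}, we have $QF_{(i)}Q=3^{\ell-|i|}4^{-\ell}Q$.
Hence
\begin{equation}\label{eq:compression}
QZQ=\delta\kappa B\,Q,\qquad\text{where }\kappa=(3/44)^\ell\,6^{1-2^\ell}.
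\end{equation}
Finally, we make $X(Z)+1$ and $\theta=X(Z)+(1+\delta Q)$ available.
We also make $1-Y$ available for every operator $Y$ stored so far.
The whole program has length $O(s^2)$.

Choose $K$ so large that Proposition~\ref{prop:program} applies to this program.
Then all its operators belong to $\GL(V_p)$.
For $j<6s$ and $t=\pm k\delta_j/8$ with $1\le k\le4$, the scalar $\mu(t)$ was stored.
So $1-\mu(t)=2/(2+t)$ is a unit of $\Z_{(p)}$.
Therefore $256-k^2\delta_j^2$ is a unit.
Since $p\ge13$, it follows by induction that $\delta_0,\ldots,\delta_{6s}$ are units, and $\kappa$ is a unit as well.
This proves the first statement.

Since $(X(Z)+1)^{-1}=(1-Z)/2$, the operator
\[
\theta\,(X(Z)+1)^{-1}=1+\tfrac12\delta Q(1-Z)
\]
belongs to $\GL(V_p)$.
It preserves the image of $Q$ and acts trivially on the quotient.
By~\eqref{eq:compression}, it acts on the image of $Q$ by the scalar
\[
1+\tfrac12\delta(1-\delta\kappa B)=\tfrac12\delta^2\kappa\,(\xi_{\ell,s}-B).
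\]
A positive power of this rational number is a unit of $\Z_{(p)}$.
Hence $\xi_{\ell,s}-B$ is a unit.
\qed

\subsection{Proof of Theorem~\ref{thm:certificates}}
We identify a string in $\{0,1\}^L$ with an integer in $[0,2^L)$.
We use the following generator of Babai, Fortnow, Nisan and Wigderson.

\begin{thm}[{\cite{BFNW,KvM}; see \cite[Section~3]{ABKMR}}]\label{thm:generator}
Let $\mathcal{L}$ be a language and $\varepsilon>0$.
There are maps $G_L\colon\{0,1\}^{\lceil L^\varepsilon\rceil}\to\{0,1\}^L$, computable in space $O(L^\varepsilon)$ with oracle queries to $\mathcal{L}$ of length $O(L^\varepsilon)$, which have the following property.
Let $\mathcal{T}$ be a set of strings and $c$ a constant such that
\[
\bigl\lvert\Pr_B[B\in\mathcal{T}]-\Pr_y[G_L(y)\in\mathcal{T}]\bigr\rvert\ge L^{-c}
\]
for all sufficiently large $L$, where $B\in\{0,1\}^L$ and $y$ are uniformly distributed.
Then $\mathcal{L}$ has circuits of polynomial size with oracle gates for $\mathcal{T}$.
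\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:certificates}]
For large $L$, put
\[
n=\lfloor(L/4)^{1/C}\rfloor,\qquad s=\lfloor(n/K)^{1/2}\rfloor,\qquad\ell=\lceil\log_2L\rceil,
\]
and take $m$ as in assumption~(2).
Then $m\le L/4$ and $\ell\le L^{1/(3C)}\le s$.
Let $\mathcal{G}$ be the set of primes $p$ with $m$ binary digits such that $(n,p)\in\mathcal{C}$.
We define $\mathcal{T}$ in length $L$ by
\[
\mathcal{T}_L=\{B\in[0,2^L)\mid B\equiv\xi_{\ell,s}\pmod p\text{ for some }p\in\mathcal{G}\}.
\]
By the first statement of Theorem~\ref{thm:incompressible}, the residue of $\xi_{\ell,s}$ is defined, and it is computed by $O(s)$ operations in $\F_p$.
Hence $\mathcal{T}\in\NP/\poly$.
By the second statement, no element of $\mathcal{T}_L$ has a description of size $(\ell,s)$.

Next we show that $\mathcal{T}_L$ is large.
Choose $N=\lceil2^m/m^C\rceil$ primes in $\mathcal{G}$, and let $\eta$ be the sum of their reciprocals.
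For large $L$ we have $m^{-C}\le\eta\le1/2$.
The proportion of $[0,2^L)$ which lies in a given class modulo $q$ differs from $1/q$ by at most $2^{-L}$.
Applying this to $q=p$ and $q=pp'$, we get from the Bonferroni inequality that
\[
\Pr_B[B\in\mathcal{T}_L]\ge\eta-\tfrac12\eta^2-N^22^{-L}\ge\tfrac34\eta-2^{-2m}\ge\tfrac12m^{-C}\ge L^{-C}
\]
for large $L$.

Let $\mathcal{L}$ be the $\PSPACE$-complete language of true quantified Boolean formulas, and consider the maps $G_L$ in Theorem~\ref{thm:generator}.
The $i$-th digit of $G_L(y)$ is computed from $L$, $y$ and $i$ in space $L^{O(\varepsilon)}$, without an oracle.
For $i\ge L$ we take this digit to be $0$.
The reduction in~\cite{SM} expresses it, for fixed $L$ and $y$, by a quantified Boolean formula of size $L^{O(\varepsilon)}$ whose free variables are the $\ell$ digits of $i$.
The implied constants in the exponents are absolute.
So, if $\varepsilon$ is small enough in terms of $C$, then $G_L(y)$ has a description of size $(\ell,s)$ for all large $L$ and all $y$.
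Therefore $G_L(y)\notin\mathcal{T}_L$.

By Theorem~\ref{thm:generator}, $\mathcal{L}$ has circuits of polynomial size with an $\NP$ oracle.
We conclude by the argument of Karp and Lipton~\cite{KL}.
To decide a formula, we guess such circuits for all lengths up to a suitable polynomial bound.
We then check universally that they are correct on formulas without quantifiers and consistent with the elimination of the first quantifier.
Hence $\mathcal{L}\in\Sigma_3^{\mathrm{P}}$, and so $\PSPACE=\Sigma_3^{\mathrm{P}}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Recall that a prime $p\ge2n$ is not exceptional for $n$ if Lusztig's formula holds for $\SL_n$ in characteristic $p$.
Assume that (1) is false.
Let $\mathcal{C}$ consist of the pairs $(n,p)$ with $n$ sufficiently large and $p>\exp(n^C)$ prime.
This set is decidable in polynomial time.
Put $m=\lceil2n^C\rceil+2$.
By the prime number theorem, there are at least $2^m/m^2$ primes with $m$ binary digits when $n$ is large, and all of them exceed $\exp(n^C)$.
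So Theorem~\ref{thm:certificates} applies with $C+1$ in place of $C$, which is a contradiction.

For (2), let $\mathcal{C}$ consist of the pairs $(n,p)$ with $p\ge2n$ prime for which there is a proof of length at most $n^C$.
This set belongs to $\NP$.
If (2) were false, then $\mathcal{C}$ would satisfy both assumptions of Theorem~\ref{thm:certificates}.
\end{proof}

\end{document}
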